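\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\pair}[1]{\langle#1\rangle}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Ce}{\operatorname{Ce}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\vol}{\operatorname{vol}}
\def\qq{\mathbb{Q}}
\def\qbar{\overline{\mathbb{Q}}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\cc{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\DD{\mathbb{D}}
\def\AAA{\mathcal{A}}
\def\oo{\mathcal{O}}
\def\ft{\mathfrak{t}}
\def\eps{\epsilon}
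\numberwithin{equation}{section}

\begin{document}

\title{On the height of Ceresa cycles in an isogeny class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every abelian threefold over $\qbar$, outside two explicit classes with complex multiplication, carries an infinite-dimensional space of transcendental one-cycles on which the Beilinson-Bloch height pairing is positive definite.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}
\renewcommand*{\thethm}{\Alph{thm}}

Let $A$ be an abelian threefold over $\qbar$. All Chow groups in this paper have rational coefficients. By K\"unnemann \cite{ku}, the Beilinson-Bloch height pairing $\pair{\cdot,\cdot}$ is defined on the space $\CH^2(A)_{\mathrm{hom}}$ of homologically trivial one-cycles on $A$. A class $z$ in this space is \emph{primitive} for a symmetric ample line bundle $L$ if $L\cdot z=0$. The Hodge index conjecture of Beilinson \cite{be} asserts that the pairing is positive definite on primitive classes.

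On algebraically trivial cycles the pairing reduces to a N\'eron-Tate pairing. The difficulty therefore lies with the cycles orthogonal to all algebraically trivial ones, which we call \emph{transcendental}. The basic source of such cycles is the Ceresa cycle. Let $X$ be a curve of genus three, embedded in its jacobian by means of a divisor class $\xi$ with $4\xi=K_X$, and put $\Ce(X)=\frac12(X-[-1]_*X)$. By S.\ Zhang \cite{zh}, the height of $\Ce(X)$ is a fixed positive multiple of the height of a canonical Gross-Schoen cycle \cite{gs} on $X^3$.

R.\ de Jong \cite{dj} found a sequence of curves of genus three along which this height is unbounded. Z.\ Gao and S.\ Zhang \cite{gz} then proved that on a dense open subset of the moduli space of curves it is at least $\eps\, h_{\mathrm{Fal}}(X)-C$, for constants $\eps>0$ and $C$. In both results the threefold moves, and one obtains a single cycle on each member of large height. Beilinson's conjecture, however, concerns a quadratic form on the cycles of one fixed variety. Our main result treats this situation.

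\begin{thm} \label{main}
Let $A$ be an abelian threefold over $\qbar$. Assume that $A$ is neither
\begin{itemize}
\item[(i)] isogenous to the cube of an elliptic curve with complex multiplication, nor
\item[(ii)] simple, with complex multiplication by a sextic field that contains an imaginary quadratic field.
\end{itemize}
Then $\CH^2(A)_{\mathrm{hom}}$ has a subspace of infinite dimension which consists of transcendental classes, primitive for every symmetric ample line bundle, and on which the height pairing is positive definite.
\end{thm}

The theorem covers every abelian threefold without complex multiplication. It also covers every product of three elliptic curves other than those in (i). The subspace in the theorem injects into the Griffiths group of $A$, and into the quotient of $\CH^2(A)_{\mathrm{hom}}$ by the kernel of the height pairing. Both groups thus have infinite rank.

Our cycles are projections of Ceresa cycles of jacobians isogenous to $A$. For the Ceresa cycles themselves we obtain a statement with no exceptions.

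\begin{thm} \label{gram}
Let $A$ be any abelian threefold over $\qbar$, let $n\geq1$ and let $R>0$. There are non-hyperelliptic curves $X_1,\ldots,X_n$ of genus three over $\qbar$ and isogenies $f_i\colon\Jac X_i\to A$ such that all eigenvalues of the matrix
\[ \left( \frac{\pair{f_{i*}\Ce(X_i),f_{j*}\Ce(X_j)}}{\sqrt{\deg f_i\,\deg f_j}} \right)_{1\le i,j\le n} \]
are larger than $R$.
\end{thm}

The diagonal entries are the heights of the $\Ce(X_i)$. So the case $n=1$ says that Gross-Schoen heights are unbounded in every isogeny class. This case already follows by combining \cite{gz} with a finiteness theorem of M.\ Kisin and L.\ Mocz \cite{km}. What is new is the control of the off-diagonal entries for all $n$, and, in Theorem~\ref{main}, of the transcendental part.

We stress that we do not determine the sign of the height of a prescribed cycle. In particular we do not prove Zhang's conjecture that every Gross-Schoen cycle has non-negative height. We show that the inequality predicted by Beilinson holds on a subspace of infinite dimension.

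The idea of producing cycles from isogenous jacobians is due to M.\ Nori \cite{no}, who showed in this way that the Griffiths group of the generic complex abelian threefold has infinite rank. Over $\qbar$, C.\ Schoen \cite{sc} obtained infinite rank for certain elliptic modular threefolds, and curves of genus three on triple products of elliptic curves were studied in \cite{bst}. These works do not address the sign of the height pairing.

For the proof we place $A$ in a family of abelian threefolds in which its isogeny class is dense, and over which the transcendental part of $H_3(A)$ extends. We choose $n$ isogenies, and obtain $n$ families of cycles. A formula of K.\ Gu \cite{gu} expresses their height pairings through adelic line bundles on the base. As in \cite{gz}, a lower bound for heights follows once the curvature form is positive at some point. We pass from curvature to bigness by a theorem of K.\ Dong \cite{do}.

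The main point is to arrange positivity of the curvature for \emph{every real} linear combination of the $n$ cycles. A further difficulty is that each Ceresa cycle is defined only up to a sign, over which we have no control. We deal with both issues by a computation at the Klein quartic, a curve also used by R.\ Hain in \cite{ha}, followed by the mixing theorem of Howe and Moore. A compactness argument in the coefficients, of the kind used by P.\ Habegger in \cite{hb}, then yields a lower bound for the whole Gram matrix. The theorem of Kisin and Mocz supplies members of the isogeny class at which this bound is positive.

In Section \ref{sec:heights} we collect the facts on heights that we need. In Section \ref{sec:criterion} we compute the curvature and prove the lower bound for Gram matrices. The family containing $A$ is constructed in Section \ref{sec:family}. Section \ref{sec:klein} contains the computation at the Klein quartic, and the isogenies are chosen in Section \ref{sec:isogenies}. Theorems \ref{main} and \ref{gram} are proved in Section \ref{sec:proofs}.

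\renewcommand*{\thethm}{\arabic{section}.\arabic{thm}}

\section{Heights and adelic line bundles} \label{sec:heights}

Heights are divided by the degree of a field of definition. We use two standard properties of the height pairing, for which see \cite{be} \cite{bl} \cite{ku}. It is compatible with correspondences, and on a curve it is the N\'eron-Tate pairing up to sign. In particular $\pair{f_*z,f_*w}=\deg f\cdot\pair{z,w}$ for an isogeny $f$.

Let $A$ be an abelian threefold over $\qbar$. For a one-cycle $V$ on $A$ we write
\[ \Ce(V)=\tfrac12\,(V-[-1]_*V)\,. \]
This class is homologically trivial. It is the component of $V$ in the summand $\CH^2_1(A)$ of the Beauville decomposition \cite{bv}. Its Abel-Jacobi image lies in the intermediate jacobian of $H_3(A,\qq)$.

If $L$ is symmetric, then $L\cdot\Ce(V)$ lies in $\CH^3_1(A)$, which the Albanese map identifies with $A(\qbar)\otimes\qq$. Hence $\Ce(V)$ is primitive for $L$ as soon as its Abel-Jacobi image comes from a sub-Hodge structure of $H_3(A,\qq)$ that is killed by $c_1(L)$.

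Let $L$ be symmetric, ample and rigidified, and let $\bar L$ be its canonical adelic extension. Put $\bar Q=m^*\bar L-p_1^*\bar L-p_2^*\bar L$ on $A\times A$, where $m$ is the addition.

\begin{thm}[K.\ Gu {\cite[Theorem 1.3 and Remark 1.5]{gu}}] \label{gu}
Suppose that $A$, $L$ and $V$ are defined over the number field $k$, and that $\Ce(V)$ is primitive for $L$. Then
\[ h^0(L)\,\pair{\Ce(V),\Ce(V)}=-\frac{\bar Q^3\cdot[V\times V]}{6\,[k:\qq]}\,. \]
\end{thm}

For a curve in its jacobian this formula goes back to \cite{zh}.

We also use the adelic line bundles of X.\ Yuan and S.\ Zhang \cite{yz}. Let $S$ be a smooth, geometrically irreducible, quasi-projective variety of dimension $d\ge1$ over a number field embedded in $\cc$. An adelic $\qq$-line bundle $\bar B$ on $S$ has a height function $h_{\bar B}$ on $S(\qbar)$, a curvature current $c_1(\bar B)$ on $S(\cc)$, and a geometric part $\tilde B$. If $\bar B$ is nef then $h_{\bar B}\ge0$. An integrable $\bar B$ is a difference of two nef ones.

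\begin{thm} \label{adelic}
Let $\bar B$ and $\bar N$ be integrable adelic $\qq$-line bundles on $S$.
\begin{itemize}
\item[(a)] If $c_1(\bar B)$ is semipositive, then $\tilde B$ is nef \cite[Theorem 1.2]{do}.
\item[(b)] One has $\tilde B^d=\int_{S(\cc)}c_1(\bar B)^d$ \cite[Lemma 5.4.4]{yz} \cite{guo}.
\item[(c)] If $\tilde B$ and $\tilde N$ are nef, then $\vol(\tilde B-\tilde N)\ge\tilde B^d-d\,\tilde B^{d-1}\tilde N$ \cite[Theorem 5.2.2]{yz}.
\item[(d)] If $\vol(\tilde B)>0$, then $h_{\bar B}$ is bounded from below on the algebraic points of a dense open subset of $S$ \cite[Section 5.3]{yz}.
\end{itemize}
\end{thm}

Finally we need to know that an isogeny class has few members of small height.

\begin{thm}[Kisin, Mocz \cite{km}] \label{kisinmocz}
Let $A$ be an abelian variety over $\qbar$ that satisfies the Mumford-Tate conjecture, and let $C\in\rr$. Up to isomorphism, only finitely many abelian varieties over $\qbar$ are isogenous to $A$ and have stable Faltings height at most $C$.
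\end{thm}

The hypothesis holds whenever $\dim A\le3$. The Mumford-Tate conjecture is known for elliptic curves \cite{se} and for simple abelian varieties of prime dimension \cite{ch}, and it is stable under products \cite{co}.

\section{A lower bound for Gram matrices} \label{sec:criterion}

Let $S$ be as above, and let $\AAA\to S$ be an abelian scheme of relative dimension three. Fix a symmetric, rigidified, relatively ample line bundle $L$ on $\AAA$. By \cite[Section 6.1]{yz} it has a canonical nef adelic extension $\bar L$, and we form $\bar Q$ on $\AAA\times_S\AAA$ as before.

By a \emph{relative cycle} we mean a formal sum $V=\sum_ka_kC_k$ with $a_k\in\qq$, where each $C_k$ is a smooth projective curve over $S$ equipped with an $S$-morphism to $\AAA$. Its fibers push forward to one-cycles $V_s$ on $\AAA_s$. For two relative cycles we put
\[ \bar B(V,V')=-\frac16\sum_{k,l}a_ka'_l\,\pair{\bar Q,\bar Q,\bar Q}_{C_k\times_SC'_l/S}\,, \]
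using the Deligne pairing of \cite[Theorem 4.1.3]{yz}. This is an integrable adelic $\qq$-line bundle on $S$. If $s\in S(\qbar)$ and $\Ce(V_s)$ is primitive, then Theorem \ref{gu} gives
\begin{equation} \label{heightB}
h_{\bar B(V,V)}(s)=h^0(L_s)\,\pair{\Ce(V_s),\Ce(V_s)}\,.
\end{equation}

Over a small ball in $S(\cc)$ the family $\AAA$ is canonically trivial as a family of real tori. So every class $\omega$ in the cohomology of a fiber is represented by a closed form $\tilde\omega$ with constant coefficients in the coordinates of this trivialization, the \emph{Betti coordinates}. Choose three-chains $\Gamma_s$ that vary continuously and satisfy $\partial\Gamma_s=\Ce(V_s)$. Then $\omega\mapsto\int_{\Gamma_s}\tilde\omega$ defines a function $b_V$ on the ball with values in $H_3(\AAA_s,\rr)$. It lifts the Abel-Jacobi image of $\Ce(V_s)$, and is unique up to a constant.

As $[-1]$ changes the sign of $\tilde\omega$, Stokes' theorem gives
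\begin{equation} \label{stokes}
d\,\pair{b_V,\omega}=\pm\int_{V/S}\tilde\omega\,,
\end{equation}
with a sign that depends only on conventions. We write $\partial b_V$ for the restriction of $db_V$ to holomorphic tangent vectors.

\begin{lem} \label{curvature}
Let $s\in S(\cc)$. The map $\partial b_V(s)$ takes its values in the summand of $H_3(\AAA_s,\cc)$ dual to $H^{2,1}$. There is a positive definite hermitian norm on this summand, independent of $V$, such that the form $c_1(\bar B(V,V))$ at $s$ is the $(1,1)$-form associated to the hermitian form $\xi\mapsto\|\partial b_V(\xi)\|^2$.
\end{lem}

\begin{proof}
The curvature of $\bar L$ is the Betti form, which has constant coefficients in Betti coordinates; see \cite[Section 2]{dgh}. Thus we can write
\[ c_1(\bar L)=\tfrac i2\sum_{k=1}^3e_k\wedge\bar e_k\,, \]
where the $e_k$ have constant coefficients and restrict to a basis of the holomorphic one-forms on $\AAA_s$. At the points of $\AAA_s$ the $e_k$ have type $(1,0)$ as forms on the total space. Indeed, if $z=x+\tau y$ with $x,y$ the Betti coordinates, then $dx+\tau\,dy=dz-d\tau\cdot y$.

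Integration over the fibers of $V$ lowers the type of a form by $(1,1)$. So at $s$ it kills the forms of type $(3,0)$ and $(0,3)$, and it sends those of type $(1,2)$ to forms of type $(0,1)$. With (\ref{stokes}) this proves the first assertion. It also shows that the $(1,0)$-forms
\[ \alpha_{jkl}=\tfrac i2\int_{V/S}e_j\wedge e_k\wedge\bar e_l \]
at $s$ are, up to a constant factor, the coordinates of $\partial b_V(s)$.

Denote forms on the second factor of $\AAA\times_S\AAA$ by a prime. Then $c_1(\bar Q)=\frac i2(p+p')$, with $p=\sum_ke_k\wedge\bar e'_k$ and $p'=\sum_ke'_k\wedge\bar e_k$. We integrate $c_1(\bar Q)^3$ over the fibers of $V\times_SV$, at $s$. The terms $p^3$ and $p'^3$ contribute zero. Next,
\[ p^2p'=\sum_{j,k,l}(e_j\wedge e_k\wedge\bar e_l)\wedge(\bar e'_j\wedge\bar e'_k\wedge e'_l)\,, \]
so that $(\frac i2)^2p^2p'$ integrates to $-\sum\alpha_{jkl}\wedge\bar\alpha_{jkl}$. By symmetry the same holds for $(\frac i2)^2pp'^2$. The curvature of a Deligne pairing is the fiber integral of the product of the curvatures. We conclude that
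\[ c_1(\bar B(V,V))=\tfrac i2\sum_{j,k,l}\alpha_{jkl}\wedge\bar\alpha_{jkl} \]
at $s$, as required.
\end{proof}

Let $h$ be a Weil height on $S(\qbar)$ attached to an ample line bundle on a projective compactification of $S$.

\begin{prop} \label{criterion}
Let $V_1,\ldots,V_n$ be relative cycles, and put $z_{i,s}=\Ce(V_{i,s})$. Assume that $z_{i,s}$ is primitive for all $i$ and all $s\in S(\qbar)$. Assume also that for every non-zero $c\in\rr^n$ there is a point of $S(\cc)$ at which $\sum_ic_i\,\partial b_{V_i}$ is injective. Then there exist $\eps>0$, $C\in\rr$ and a dense open subset $S^\circ\subset S$ such that
\[ \sum_{i,j}c_ic_j\pair{z_{i,s},z_{j,s}}\ge(\eps\,h(s)-C)\,|c|^2 \]
for all $s\in S^\circ(\qbar)$ and all $c\in\rr^n$.
\end{prop}

\begin{proof}
Put $\bar B_{ij}=\bar B(V_i,V_j)$. For $c\in\rr^n$ set
\[ \beta_c=\sum_{i,j}c_ic_j\,c_1(\bar B_{ij})\,,\qquad h_c=\sum_{i,j}c_ic_j\,h_{\bar B_{ij}}\,. \]
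For rational $c$ these are the curvature and the height function of $\bar B_c=\sum c_ic_j\bar B_{ij}$, which is the bundle attached to the relative cycle $\sum c_iV_i$. Lemma \ref{curvature} and (\ref{heightB}) apply to rational $c$, and their conclusions extend to real $c$ by continuity. Thus $\beta_c$ is semipositive, it is positive definite wherever $\sum c_i\,\partial b_{V_i}$ is injective, and
\[ h_c(s)=h^0(L_s)\sum_{i,j}c_ic_j\pair{z_{i,s},z_{j,s}}\,. \]

Let $K=\{c\in\rr^n:\frac12\le|c|\le2\}$. By the assumption and the compactness of $K$, there is a finite union $D\subset S(\cc)$ of closed balls such that for each $c\in K$ the form $\beta_c$ is positive definite at some point of $D$. The function $c\mapsto\int_D\beta_c^d$ is continuous and positive on $K$, so it is at least some $v>0$. By Theorem \ref{adelic}(a) and (b), for every rational $c\in K$ the bundle $\tilde B_c$ is nef and satisfies $\tilde B_c^d\ge v$.

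Write $\bar B_{ij}=\bar B_{ij}^+-\bar B_{ij}^-$ with $\bar B^\pm_{ij}$ nef. Let $\bar N$ be the sum of all the $\bar B_{ij}^\pm$ and of a nef adelic line bundle whose height function is $h+O(1)$. Then $\bar N$ is nef, and we have
\[ |h_{\bar B_{ij}}|\le h_{\bar N}\,,\qquad h_{\bar N}\ge h-O(1)\,. \]
The number $\tilde B_c^{d-1}\tilde N$ is a polynomial in $c$, hence bounded on $K$. By Theorem \ref{adelic}(c) there is a rational $\eta>0$ such that $\vol(\tilde B_c-\eta\tilde N)>0$ for \emph{all} rational $c\in K$. By Theorem \ref{adelic}(d), for each such $c$ we have
\begin{equation} \label{rational}
h_c\ge\eta\,h_{\bar N}-C_c
\end{equation}
on a dense open subset $S_c$ of $S$, for some constant $C_c$.

Choose a finite set $F\subset K\cap\qq^n$ such that every unit vector $c$ is within distance $\eta/(6n)$ of some $c'\in F$. For such $c$ and $c'$ we have
\[ \sum_{i,j}|c_ic_j-c'_ic'_j|\le n\,|c-c'|\,(|c|+|c'|)\le\eta/2\,, \]
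and therefore $|h_c-h_{c'}|\le\frac\eta2h_{\bar N}$. Put $S^\circ=\bigcap_{c'\in F}S_{c'}$. By (\ref{rational}), on $S^\circ$ we have $h_c\ge\frac\eta2h_{\bar N}-\max_{c'\in F}C_{c'}$ for all unit vectors $c$. The proposition follows.
\end{proof}

\section{Deforming the transcendental part} \label{sec:family}

Let $A$ be a principally polarized abelian threefold over $\qbar\subset\cc$. Put $\Lambda=H_1(A,\zz)$ and $H=\Lambda\otimes\qq$, and let $\psi$ be the symplectic form on $H$. Let $\HH$ be the Siegel space of $(H_\rr,\psi)$, and let $x_0\in\HH$ be the complex structure of $A$. We write $H_\cc=U\oplus\bar U$, where $U$ is the tangent space of $A$. The holomorphic tangent space of $\HH$ at $x_0$ is $\Sym^2U$. We view it as the space of those elements of $\Lie\Sp(H_\cc)$ that kill $U$ and map $\bar U$ into $U$.

Put $W=\bigwedge^3H=H_3(A,\qq)$, and write $W^{p,q}=\bigwedge^pU\otimes\bigwedge^q\bar U$. The form $\psi$ induces a non-degenerate pairing on $W$, which we also call $\psi$. Let $P\subset W$ be the primitive part.

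Let $W_{\mathrm{tr}}$ be the smallest rational sub-Hodge structure of $W$ whose complexification contains $W^{3,0}$. It is contained in $P$. Since $W^{3,0}$ is a line, $W_{\mathrm{tr}}$ is irreducible. Hence it has no non-zero morphism to a Tate twist of the first homology of a variety.

Suppose that $A=A_1\times A_2$ as polarized varieties, where $A_2$ may be zero. Let $D\subset\End(A_1)\otimes\qq$ be a subalgebra that is stable under the Rosati involution. Let $G\subset\Sp(H)$ be the group of elements that act trivially on $H_1(A_2)$, and preserve $H_1(A_1)$ and commute with $D$ there. Put $\DD=G(\rr)x_0\subset\HH$, and let
\[ \ft=\Sym^2U\cap\Lie G_\cc \]
be the tangent space of $\DD$ at $x_0$. We need the cases in the following table. Here $g_1=\dim A_1$, the vectors $v,v_1,\ldots,v_{g_1}$ lie in $U$, the $v_i$ are linearly independent, and $U'\subset U$ is a plane not containing $v$.

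\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l}
$D$ & $G(\rr)$ & $\ft$ \\ \hline
$\qq$, with $g_1=3$ & $\Sp_6(\rr)$ & $\Sym^2U$ \\
$\qq$, with $g_1=2$ & $\Sp_4(\rr)$ & $\Sym^2U'$ \\
totally real field of degree $g_1$ & $\SL_2(\rr)^{g_1}$ & $\cc v_1^2+\cdots+\cc v_{g_1}^2$ \\
$M_{g_1}(\qq)$, or indefinite quaternion with $g_1=2$ & $\SL_2(\rr)$ & a line \\
imaginary quadratic of signature $(2,1)$ & $\mathrm U(2,1)$ & $v\cdot U'$
\end{tabular}
\end{center}

In each case $G$ is connected, and $G(\rr)$ is connected and non-compact. We call $(G,T)$ a \emph{good pair} if $G$ occurs in the table and $T\subset P$ is a $G$-stable rational sub-Hodge structure with $W^{3,0}\subset T_\cc$. For example, $(\Sp(H),P)$ is always a good pair.

We recall a theorem of B.\ Moonen and Yu.\ Zarhin \cite{mz}. For an abelian variety of dimension at most three, the Hodge group is the centralizer of the endomorphism algebra in the symplectic group, and all Hodge classes on all its powers are polynomials in divisor classes.

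\begin{prop} \label{goodpair}
Let $A$ be as in Theorem \ref{main}. After replacing $A$ by an isogenous variety, there is a group $G$ such that $(G,W_{\mathrm{tr}})$ is a good pair.
\end{prop}

\begin{proof}
We may assume that $A$ is the product of its isotypic components, each of them principally polarized.

Suppose first that some isotypic component $A_1$ is not of CM type, and take $D=\End(A_1)\otimes\qq$. By the classification of endomorphism algebras in dimension at most three, recalled in \cite{mz}, we are in one of the cases of the table. The group $G$ is contained in the Hodge group of $A$, so it preserves $W_{\mathrm{tr}}$.

Next suppose that $A$ is of CM type and has an isotypic component $A_1$ of dimension one, with CM field $k$. Take $D=\qq$. Let $T_2\subset H_2(A_2,\qq)$ be the transcendental part. It has dimension one over its field $K$ of Hodge endomorphisms, and there are three possibilities.
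\begin{itemize}
\item If $A_2$ is isogenous to a square, then $K$ is the CM field of the elliptic factor.
\item If $A_2$ is a product of two non-isogenous elliptic curves, then $K$ is the compositum of their CM fields.
\item If $A_2$ is simple, then $K$ is the reflex field, a quartic CM field without imaginary quadratic subfield.
\end{itemize}
In no case does $k$ embed into $K$, because $A_1$ is not an isogeny factor of $A_2$. So $K\otimes k$ is a field, and $H_1(A_1,\qq)\otimes T_2$ has dimension one over it. The line $W^{3,0}$ is an eigenline for this field, and its conjugates under the automorphisms of $\cc$ span the complexification. Therefore $W_{\mathrm{tr}}=H_1(A_1,\qq)\otimes T_2$, which is stable under $G=\SL_2$.

In the remaining case $A$ is isotypic of CM type. By assumption it is then simple, and its CM field $K$ has no imaginary quadratic subfield. Take $A_1=A$, and let $D$ be the totally real cubic subfield of $K$. Then $H_\cc=H^{(1)}\oplus H^{(2)}\oplus H^{(3)}$ according to the embeddings of $D$. The space $H^{(1)}\otimes H^{(2)}\otimes H^{(3)}$ is the sum of eight lines indexed by the CM types of $K$, and one of these lines is $W^{3,0}$. The Galois group permutes the eight CM types transitively \cite{dod}. So this space is the complexification of $W_{\mathrm{tr}}$, and it is stable under $G$.
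\end{proof}

From now on, until the last section, we fix a good pair $(G,T)$. Let $\pi\colon W\to T$ be the projection that is orthogonal for $\psi$. It commutes with $G$, and it is a morphism of Hodge structures at $x_0$. Hence it is a morphism of Hodge structures at every point of $\DD$.

\section{The Ceresa cycle at the Klein quartic} \label{sec:klein}

For $u\in\Sp(H_\rr)$ and $x\in\HH$, let $A(u,x)$ be the torus $H_\rr/u\Lambda$, with complex structure $x$ and principal polarization $\psi$. Let $\oo\subset\Sp(H_\rr)/\Sp(\Lambda)$ be the open set of those $u$ for which $A(u,x_0)$ is the jacobian of a non-hyperelliptic curve.

Let $u\in\oo$. For $x$ near $x_0$ the varieties $A(u,x)$ contain a holomorphic family of curves, embedded by means of fourth roots of the canonical class. This family is unique up to translation by a torsion section and the action of $[-1]$. The Abel-Jacobi images of its Ceresa cycles are primitive \cite[Lemma 5.1.5]{zh}. Applying the operation $\partial b$ of Section \ref{sec:criterion} at $x_0$, we obtain a linear map
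\[ M(u)\colon\Sym^2U\longrightarrow P_\cc\cap W^{2,1}\,. \]
It is well defined up to sign, and as such it depends continuously on $u\in\oo$.

An element $g\in\Sp(H_\rr)$ induces an isomorphism $A(u,x)\to A(gu,gx)$. Consequently:
\begin{equation} \label{transport}
\text{the derivative at $gx_0$ for the lattice $gu\Lambda$ equals }\pm\,g\circ M(u)\circ g^{-1}\,.
\end{equation}
In particular $M(gu)=\pm\,gM(u)g^{-1}$ if $g$ fixes $x_0$.

Choose a generator $\Omega$ of $W^{0,3}$, and define a bilinear form on $\Sym^2U$ by
\[ \mu_u(\xi,\eta)=\psi(M(u)\xi,\eta\,\Omega)\,. \]
The map $\eta\mapsto\eta\,\Omega$ is an isomorphism from $\Sym^2U$ onto $P_\cc\cap W^{1,2}$, since it is injective and both spaces have dimension six. So $\mu_u$ vanishes only if $M(u)$ does.

Choose $u_1\in\oo$ such that $A(u_1,x_0)$ is the jacobian of the Klein quartic. In suitable coordinates on $U$ the canonical model of this curve is given by
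\[ f=x^3y+y^3z+z^3x\,. \]
Let $F$ be the linear form on $\Sym^4U$ determined by $F(v^4)=f(v)$.

\begin{lem} \label{klein}
The form $\mu_{u_1}$ is a non-zero multiple of $(\xi,\eta)\mapsto F(\xi\eta)$, and it is non-degenerate.
\end{lem}

\begin{proof}
The Griffiths infinitesimal invariant of the Ceresa normal function at $u_1$ is the class of $M(u_1)$ in a quotient space. By A.\ Collino and G.\ Pirola \cite{cp}, this invariant is non-zero for every non-hyperelliptic curve of genus three. Hence $\mu_{u_1}\ne0$.

The automorphism group of the curve is simple of order $168$, so it has no non-trivial characters. It therefore fixes $\Omega$ and $f$, and by (\ref{transport}) it fixes $M(u_1)$. Thus both bilinear forms are invariant and non-zero. The representation $\Sym^2U$ of this group is irreducible, and we conclude by Schur's lemma.
\end{proof}

\begin{lem} \label{restrict}
For each subspace $\ft$ in the table there is an $a\in\GL(U)$ such that $F(\xi\eta)$ is non-degenerate on $a\ft$.
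\end{lem}

\begin{proof}
For $\ft=\Sym^2U$ this is part of Lemma \ref{klein}.

Let $\ft=\cc q$ be a line. The translates of $q^2$ span the irreducible representation $\Sym^4U$ of $\GL(U)$. So $F$ is non-zero on one of them.

Let $\ft=\Sym^2U'$. The restriction of $f$ to the plane $z=x$ is $x^4+x^3y+xy^3$. In the monomial basis the Gram determinant on this plane is
\[ \det\begin{pmatrix}1&1/4&0\\1/4&0&1/4\\0&1/4&0\end{pmatrix}=-\frac1{16}\ne0\,. \]

Let $\ft=v\cdot U'$. For $v=(1,0,0)$ the quadratic form $w\mapsto F(v^2w^2)$ is a non-zero multiple of $xy$. It is non-degenerate on a general plane $U'$, and such a plane does not contain $v$.

Finally let $\ft$ be spanned by $v_1^2,\ldots,v_r^2$ with $r\le3$. We show by induction on $r$ that $\det(F(v_i^2v_j^2))$ is non-zero for general $v_1,\ldots,v_r$. The case $r=1$ is clear. Let $r\ge2$, and fix $v_1,\ldots,v_{r-1}$ with invertible Gram matrix. Suppose that the determinant vanishes for all $v_r$. Expanding it, we find that $f$ is a quadratic form in the $r-1\le2$ quadrics $w\mapsto F(v_i^2w^2)$. Then $f$ is a product of two quadrics, which is false.
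\end{proof}

For $u\in\oo$ we put
\[ m(u)=\pi\circ M(u)|_{\ft}\,\colon\ \ft\longrightarrow W^{2,1}\,, \]
again defined up to sign.

\begin{prop} \label{rotate}
There is an injective linear map $m_0\colon\ft\to W^{2,1}$ with the following property: for every $\zeta\in\cc$ with $|\zeta|=1$ there is a $u\in\oo$ such that $m(u)=\pm\,\zeta\,m_0$.
\end{prop}

\begin{proof}
The stabilizer of $x_0$ in $\Sp(H_\rr)$ is the unitary group of $U$, which is Zariski dense in $\GL(U)$. By Lemmas \ref{klein} and \ref{restrict} it contains an element $g$ such that $\mu_{u_1}$ is non-degenerate on $g^{-1}\ft$. Put $u_0=gu_1$. By (\ref{transport}) the form $\mu_{u_0}$ is non-degenerate on $\ft$.

We have $\Omega\in T_\cc$, and $T$ is stable under $G$. So $\eta\,\Omega\in T_\cc$ for all $\eta\in\ft$. For $\xi,\eta\in\ft$ it follows that
\[ \psi(m(u_0)\xi,\eta\,\Omega)=\pm\,\mu_{u_0}(\xi,\eta)\,. \]
Hence $m_0=m(u_0)$ is injective.

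Let $t\in\Sp(H_\rr)$ act on $U$ as the scalar $\zeta^{-1}$. It acts on $\Sym^2U$ by $\zeta^{-2}$ and on $W^{2,1}$ by $\zeta^{-1}$. Thus $M(tu_0)=\pm\,\zeta M(u_0)$ by (\ref{transport}), and we may take $u=tu_0$.
\end{proof}

\section{Choice of the isogenies} \label{sec:isogenies}

The next result is formulated so that the signs of the Ceresa cycles play no role.

\begin{prop} \label{choice}
Let $n\ge1$. There are rational elements $\gamma_1,\ldots,\gamma_n\in\Sp(H)$ with the following property. For every non-zero $c\in\rr^n$ there is a non-empty open set of $g\in G(\rr)$ such that $g^{-1}\gamma_i\in\oo$ for all $i$, and
\[ \sum_{i=1}^n\eps_ic_i\,m(g^{-1}\gamma_i) \]
is injective for all choices of signs $\eps_i\in\{\pm1\}$.
\end{prop}

\begin{proof}
Say that a tuple $(u_1,\ldots,u_n)\in\oo^n$ \emph{detects} $c$ if $\sum\eps_ic_i\,m(u_i)$ is injective for all choices of signs. This is an open condition on the tuple and $c$ jointly.

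Every unit vector $c$ is detected by some tuple. Indeed, for general $\zeta_1,\ldots,\zeta_n$ on the unit circle the $2^n$ numbers $\sum\eps_ic_i\zeta_i$ are all non-zero. By Proposition \ref{rotate} we can choose $u_i$ with $m(u_i)=\pm\zeta_im_0$. As the unit sphere is compact, there are finitely many non-empty open sets $\mathcal U_1,\ldots,\mathcal U_r\subset\oo^n$ such that each non-zero $c$ is detected by all tuples in one of them.

The subgroup $G(\rr)$ of the simple Lie group $\Sp(H_\rr)$ is closed and non-compact. By the theorem of Howe and Moore \cite{hm}, its action on the space $\Sp(H_\rr)/\Sp(\Lambda)$ of finite volume is mixing. Its diagonal action on the $n$-th power of this space is therefore ergodic, and almost every orbit is dense. So there are $u_1,\ldots,u_n\in\Sp(H_\rr)$ and $g_1,\ldots,g_r\in G(\rr)$ such that
\[ (g_j^{-1}u_1,\ldots,g_j^{-1}u_n)\in\mathcal U_j\qquad(j=1,\ldots,r)\,. \]
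These finitely many conditions are open in the $u_i$ and the $g_j$. Since $\Sp(H)$ is dense in $\Sp(H_\rr)$, we can replace the $u_i$ by rational elements $\gamma_i$.
\end{proof}

We now turn these data into families of cycles. Fix $n$ and $\gamma_1,\ldots,\gamma_n$ as in the proposition. Choose an integer $N\ge2$ such that $N\gamma_i^{\pm1}\Lambda\subset\Lambda$ for all $i$. Let $\Gamma\subset G(\qq)$ be the group of elements that preserve $\Lambda$ and act trivially on $\Lambda/N^2\Lambda$.

The quotient $Y=\Gamma\backslash\DD$ is a connected component of a fine moduli scheme of deformations of $A_1$, with polarization, endomorphisms and level structure. Thus $Y$ is a smooth quasi-projective variety over $\qbar$ of positive dimension. It carries a principally polarized abelian scheme $\AAA$ with fibers $A(1,x)$, whose classifying map is quasi-finite. Let $L$ be the symmetric rigidified line bundle on $\AAA$ that represents twice the polarization.

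The varieties $A(\gamma_i,x)$ form a principally polarized abelian scheme $\AAA_i$ over $Y$, namely the quotient of $\AAA$ by the constant subgroup $N^{-1}\gamma_i\Lambda/\Lambda$ of $\AAA[N^2]$. Multiplication by $N$ on $H_\rr$ induces an isogeny $\phi_i\colon\AAA_i\to\AAA$ of degree $N^6$, which acts on $W$ as $N^3$. By Proposition \ref{choice} some fiber of $\AAA_i$ is the jacobian of a non-hyperelliptic curve. Hence so is the geometric generic fiber.

The projector $\pi$ is a Hodge class on the square of every fiber of $\AAA$. By the theorem of Moonen and Zarhin it is a polynomial in divisor classes on the square of the geometric generic fiber. Spreading out, we find a smooth irreducible quasi-projective variety $S$ over $\qbar$ and an \'etale map $S\to Y$ over which we have:
\begin{itemize}
\item[(1)] for each $i$, a smooth non-hyperelliptic curve $X_i\to S$ with jacobian $\AAA_i$, embedded in $\AAA_i$ by means of a fourth root of the canonical class;
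\item[(2)] a relative correspondence $\Pi$ on $\AAA$ that acts as $\pi$ on the subspace $P$ of the third homology of each fiber;
\item[(3)] for each $i$, a relative cycle $V_i$ on $\AAA$ whose fibers represent the fibers of $N^{-3}\,\Pi_*\phi_{i*}\Ce(X_i)$.
\end{itemize}
If $T=P$ we take $\Pi$ to be the identity. All these objects are defined over some number field. Put $z_{i,s}=\Ce(V_{i,s})$. The Abel-Jacobi image of $z_{i,s}$ is that of $V_{i,s}$, so it comes from $T$. As $T\subset P$, the class $z_{i,s}$ is primitive for $L$.

\begin{thm} \label{family}
There exist $\eps>0$, $C\in\rr$ and a dense open subset $S^\circ\subset S$ such that for every $s\in S^\circ(\qbar)$ all eigenvalues of the matrix $(\pair{z_{i,s},z_{j,s}})_{i,j}$ are at least $\eps\,h(s)-C$.
\end{thm}

\begin{proof}
We check the remaining hypothesis of Proposition \ref{criterion}. Let $c\in\rr^n$ be non-zero. The image of $S(\cc)$ is dense in $Y(\cc)$. So we can choose $g$ in the open set given by Proposition \ref{choice} in such a way that some $s\in S(\cc)$ lies over $gx_0$.

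Use $g$ to identify the tangent space of $S$ at $s$ with $\ft$. Recall that $g$ commutes with $\pi$. By (\ref{transport}), applied with $u=g^{-1}\gamma_i$, we have
\[ \partial b_{V_i}(s)=\eps_i\,g\circ m(g^{-1}\gamma_i) \]
for certain signs $\eps_i$. Whatever these signs are, the map $\sum c_i\,\partial b_{V_i}(s)$ is injective.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{gram}} \label{sec:proofs}

We keep the notation of the previous section. Let $\Sigma$ be the set of points of $S^\circ(\cc)$ that lie over the orbit $G(\qq)x_0$. For $s\in\Sigma$ the fiber $\AAA_s$ is isogenous to $A$. In particular it is defined over $\qbar$, and so $s\in S^\circ(\qbar)$.

\begin{lem} \label{unbounded}
The height $h$ is unbounded on $\Sigma$.
\end{lem}

\begin{proof}
By real approximation $G(\qq)$ is dense in $G(\rr)$, so $\Sigma$ is infinite. The classifying map of $\AAA$ is quasi-finite, and an abelian variety has only finitely many principal polarizations up to isomorphism \cite{nn}. Hence the $\AAA_s$ with $s\in\Sigma$ fall into infinitely many isomorphism classes. By Theorem \ref{kisinmocz} their Faltings heights are unbounded. On the other hand, Faltings' comparison of his height with a height on the moduli space \cite{fa} shows that $h_{\mathrm{Fal}}(\AAA_s)\le C'\max\{h(s),1\}$ for some constant $C'$.
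\end{proof}

\begin{proof}[Proof of Theorem \ref{gram}]
The statement is invariant under isogeny, so we may assume that $A$ is principally polarized. Apply the preceding constructions to the good pair $(\Sp(H),P)$. Then
\[ z_{i,s}=(\deg\phi_i)^{-1/2}\,\phi_{i*}\Ce(X_{i,s})\,. \]
By Theorem \ref{family} and Lemma \ref{unbounded} there is an $s\in\Sigma$ at which all eigenvalues of the Gram matrix of the $z_{i,s}$ exceed $R$. Choose an isogeny $\lambda\colon\AAA_s\to A$, and put $f_i=\lambda\circ\phi_{i,s}$. The matrix in Theorem \ref{gram} is then equal to this Gram matrix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z(A)\subset\CH^2_1(A)$ be the space of classes whose Abel-Jacobi image comes from $W_{\mathrm{tr}}$. An isogeny identifies the spaces $Z$ of its source and target, and multiplies the height pairing by its degree. Since $W_{\mathrm{tr}}$ has no non-zero morphism to a twist of $H_1(A,\qq)$, the elements of $Z(A)$ are primitive for every symmetric ample line bundle.

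They are also transcendental. Indeed, let $z\in Z(A)$ and let $w$ be algebraically trivial. Then $w=\Theta_*a$, for a smooth projective curve $C$, a class $a\in\Pic^0(C)\otimes\qq$ and a correspondence $\Theta$ from $C$ to $A$. The morphism of Hodge structures induced by the transpose of $\Theta$ vanishes on $W_{\mathrm{tr}}$. So $\Theta^*z\in\Pic^0(C)\otimes\qq$ has trivial Abel-Jacobi image, and is therefore zero. It follows that $\pair{z,w}=\pair{\Theta^*z,a}=0$.

By Proposition \ref{goodpair} we may assume that there is a good pair $(G,W_{\mathrm{tr}})$. Apply the preceding constructions to this pair and to an integer $n\ge1$. By Theorem \ref{family} and Lemma \ref{unbounded} there is an $s\in\Sigma$ at which the Gram matrix of $z_{1,s},\ldots,z_{n,s}$ is positive definite.

Say that $s$ lies over $\gamma x_0$, with $\gamma\in G(\qq)$. Then $\gamma$ is an isomorphism of rational Hodge structures from $H_1(A)$ to $H_1(\AAA_s)$, and it preserves the subspace $T=W_{\mathrm{tr}}$ of $W$. So $T$ is also the transcendental part of $H_3(\AAA_s,\qq)$, and the $z_{i,s}$ lie in $Z(\AAA_s)$. Transporting them by an isogeny, we obtain a positive definite subspace of $Z(A)$ of dimension $n$.

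Finally let $E\subset Z(A)$ be any positive definite subspace of finite dimension $r$. By the above, $Z(A)$ has a positive definite subspace of dimension $r+1$. The latter contains a non-zero class $z$ orthogonal to $E$, and then $E\oplus\qq z$ is positive definite of dimension $r+1$. The union of an increasing chain obtained in this way is the required subspace.
\end{proof}

\begin{remark}
The hypothesis of Theorem \ref{main} is used only in Proposition \ref{goodpair}, to extend $W_{\mathrm{tr}}$ over a family of positive dimension. In the cases (i) and (ii) one can still apply Theorem \ref{family} to a larger space $T$. But then $T$ has a summand of level one at $x_0$, and our method does not show that the heights grow on the complement of this summand.
\end{remark}

\end{document}
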